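\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.3in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\CAlg}{CAlg}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator*{\colim}{colim}
\newcommand{\Sp}{\mathrm{Sp}_{n,p}}
\newcommand{\Fr}{\mathrm{Fr}_{n,p}}
\newcommand{\alg}{\mathrm{alg}}
\newcommand{\tp}{\mathrm{top}}
\newcommand{\one}{\mathbf 1}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
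\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\hE}{\widehat{\mathcal E}}
\newcommand{\hD}{\widehat{\mathcal D}}
\newcommand{\hB}{\widehat{\mathcal B}}

\begin{document}
\title[The range of monoidal algebraicity]{Chromatic homotopy theory is monoidally algebraic in an asymptotically optimal range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compare the $E(n)$-local category with Franke's algebraic model at a fixed prime $p$ with $2p\ge (n+1)(5n+3)$. Their homotopy $k$-categories are equivalent as symmetric monoidal categories for every $k\le p-(n+2)^2$, and for no $k\ge p-2$. This determines the range of monoidal algebraicity up to an additive constant depending only on the height. The best previous result, due to Barkan, reaches $k\approx 2p/(n+1)$.
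\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\paragraph{\bf Motivation and background}
At a fixed height $n\ge1$, the $\infty$-category $\Sp$ of $E(n)$-local spectra resembles algebra more closely as the prime $p$ grows. Franke \cite{Fra} proposed a model $\Fr$ for it, made of quasi-periodic complexes of sheaves on the stack of formal groups of height at most $n$. The two $\infty$-categories are never equivalent. However, Barthel, Schlank and Stapleton \cite{BSS} proved that their Pic-generated protoproducts over any non-principal ultrafilter on the primes are symmetric monoidally equivalent.

Effective versions of that theorem concern the homotopy $k$-category $h_k\cC$, obtained by $(k-1)$-truncating the mapping spaces of $\cC$. Building on \cite{Pst21}, Patchkoria and Pstr\k{a}gowski \cite{PP} constructed an equivalence $h_k\Sp\simeq h_k\Fr$ for $k\le 2p-2-n^2-n$, without regard to tensor products. Barkan \cite[Theorem A]{Bar} constructed a symmetric monoidal equivalence when
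\[
k<\frac{2p-n^2-3n-1}{n+1},
\]
and asked for the least prime that works for given $n$ and $k$. We show that the denominator can be improved to $2$ and no further.

\begin{thm*}
Let $n\ge 1$ and let $p$ be a prime with $2p\ge(n+1)(5n+3)$.
\begin{enumerate}
\item For $1\le k\le p-(n+2)^2$, there is a symmetric monoidal equivalence
\[
h_k\Sp\simeq h_k\Fr .
\]
\item For $k\ge p-2$, there is no such equivalence.
\end{enumerate}
\end{thm*}

\paragraph{\bf In more detail}
The condition $p\ge k+3(n+1)^2$ is therefore sufficient, while $p\ge k+3$ is necessary at odd primes. If $k(n,p)$ is the largest $k$ for which a symmetric monoidal equivalence exists, then $k(n,p)/p\to1$ as $p\to\infty$, at every height. For example, at $n=10$ and $p=1009$ we obtain $865\le k(n,p)\le1006$, where the previous lower bound was $171$. Like Barkan's theorem, ours yields the main result of \cite{BSS} on passing to ultraproducts of compact objects, since an ultraproduct does not see truncations whose level tends to infinity.

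Part (2) holds at all odd primes. Together with Barkan's bound, it shows that $k(1,p)=p-3$ for $p\ge5$. For $n\ge2$ we do not determine $k(n,p)$ exactly: a window of length $(n+2)^2-3$ remains. We also make no improvement when $2p<(n+1)(5n+3)$.\\

\paragraph{\bf Applications}
Multiplicative structure on local Smith--Toda complexes was obtained in \cite{BSS} for unspecified large primes. Corollary \ref{cor:ST} provides $\mathbb A_m$-multiplications for $m$ up to $p-(n+2)^2+2$.\\

\paragraph{\bf Outline of the results and proof}
We use two deformations of each category, both with a parameter $\tau$. The first, $\cD$, encodes the Adams--Novikov filtration. Its topological and algebraic versions agree modulo $\tau^{2p-2}$. The second, $\cE$, encodes the Postnikov filtration of mapping spectra, and it is an algebra over $\cD$. We must compare the two versions of $\cE$ modulo a large power of $\tau$. Doing this one arity at a time costs $n$ powers of $\tau$ per arity, because of higher Tor groups. This is the source of the denominator $n+1$.

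We use that method only to reach $\tau^{4n+1}$. From there we lift the comparison by Newton's method, as in Elkik's approximation theorem \cite{Elk}. The key result is Theorem \ref{thm:torsion}: in degrees below $p-1$, the obstruction groups are killed by $\tau^{2n}$, an exponent independent of the degree.

To prove it, we write the cotangent complex $Q$ of $\cE$ over $\cD$ as the indecomposables of a Hopf algebra whose augmentation ideal $I$ is killed by $\tau^n$. Power maps split $Q$ off $I/I^p$, as in the Hodge decomposition of Hochschild homology \cite{GS,Lod}. A weight argument shows that $I^p$ is highly connective over every valuation ring. We then descend from valuation rings through blow-ups, an idea taken from proofs of the Brian\c{c}on--Skoda theorem \cite{LT,MMRS}.

The language of deformations comes from \cite{Pst23,PV,Bar}. Lemma \ref{lem:formal} and Proposition \ref{prop:base} are variants of results of Barkan, reproved in the form that we need. Part (2) of the theorem adapts Toda's extended power argument \cite{Tod}. Its case $(n,p,k)=(1,3,1)$ is in \cite{Bar}.\\

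\paragraph{\bf Conventions}
\begin{itemize}
\item We write $\Hom$ for mapping spectra and $[-,-]$ for homotopy classes. Truncations are denoted $t_{\ge a}$, $t_{<b}$ and $t_{[a,b)}$. An object \emph{lies in degrees $[a,b)$} if it agrees with its truncation $t_{[a,b)}$.
\item Commutative algebras are $\mathbb E_\infty$-algebras, tensor products are derived, and $\Sym^wM=(M^{\otimes w})_{h\Sigma_w}$.
\item A map of algebras between presentable symmetric monoidal $\infty$-categories is a symmetric monoidal functor that preserves colimits. Our t-structures are compatible with tensor products.
\item Throughout, $n\ge1$, $p>n+1$, $q=2p-2$ and $d=n^2+n$.
\end{itemize}

\section{Recollections}

\subsection{The two categories}
Let $E$ be Morava $E$-theory and put $(A,\Lambda)=(E_0,E_0E)$. The ring $A$ is regular local of dimension $n$, and this flat Hopf algebroid presents the stack $\cX$ of formal groups of height at most $n$. Franke's category is the category of modules in $D(\cX)$ over $P=\bigoplus_j\Sigma^{2j}(\pi_2E)^{\otimes j}$. We put $\cC_\tp=\Sp$ and $\cC_\alg=\Fr$, and use three known facts.

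\begin{enumerate}
\item[(F1)] The categories $\cC_\tp$, $\cC_\alg$ and $D(\cX)$ are rigidly compactly generated, the first two by the unit. They contain descendable commutative algebras $E$, $P\otimes\Lambda$ and $\Lambda$ respectively, each of which we denote by $E$. The cosimplicial rings $\Hom(\one,E^{\otimes\bullet+1})$ are respectively $E^{\otimes\bullet+1}$, $H\pi_*(E^{\otimes\bullet+1})$ and $\Lambda^{\otimes_A\bullet}$. Each category is the limit of the module categories of its cosimplicial ring \cite[Section 5]{BSS}.
\item[(F2)] For all $E_*E$-comodules $M,M'$ we have $\Ext^s(M,M')=0$ for $s>d$ \cite[Theorem 2.4]{Pst21}.
\item[(F3)] The categories of $E_*E$-comodules and $E(n)_*E(n)$-comodules are equivalent \cite{HS}. With (F2), this shows that $\pi_*\one$ is countable in $\cC_\tp$ and $\cC_\alg$.
\end{enumerate}

\subsection{Two deformations}
For a rigidly compactly generated stable $\infty$-category $\cC$, let $\cE(\cC)$ be the category of additive presheaves of spectra on $\cC^\omega$. It carries Day convolution and the pointwise t-structure. The functor $\nu X=t_{\ge0}\Hom(-,X)$ is fully faithful and symmetric monoidal, and it preserves filtered colimits. Tensoring with $\nu X$ is t-exact. The objects $\nu X$ with $X$ compact are compact projective generators.

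The invertible objects
\[
\one(w)=t_{\ge-w}\Hom(-,\one)\simeq\Sigma^{-w}\nu(\Sigma^w\one)
\]
make $\cE(\cC)$ an algebra over filtered spectra. We write $M(w)=M\otimes\one(w)$ and $\tau\colon M\to M(1)$ for the canonical map. The twist $(1)$ lowers degrees by one. Thus $\tau^n$ is null on any object lying in degrees $[0,n)$.

Put $\one_m=t_{<m}\one$ and let $\cE/\tau^m$ denote the category of $\one_m$-modules. We use this notation in all the categories below. On objects lying in a fixed range of $m$ consecutive degrees, forgetting the $\one_m$-module structure is an equivalence.

Now let $\cC$ be one of the categories in (F1), and set
\[
\cE^s=\Mod_{\nu E^{\otimes s+1}}(\cE(\cC)).
\]
The twists of the unit generate a localizing subcategory $\cD^s\subset\cE^s$. It is the category of filtered modules over the Whitehead tower $t_{\ge*}\Hom(\one,E^{\otimes s+1})$. The right adjoint $N\colon\cE^s\to\cD^s$ of the inclusion preserves colimits and is $\cD^s$-linear. The \emph{value} of $M\in\cE^s$ at a compact object $X$ is $M[X]=N(M\otimes\nu X)$, a filtered spectrum with terms
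\[
F^wM[X]=\Hom(\one(w),M\otimes\nu X).
\]
The object $M$ is $m$-connective if and only if every $F^wM[X]$ is $(w+m)$-connective. We abbreviate $\one[X]=t_{\ge*}\Hom(\one,X\otimes E^{\otimes s+1})$ to $N(X)$.

Objects of a relative tensor product $\cE\otimes_\cD\cE'$ of such categories similarly have values $M[X,Y]\in\cD$, with
\[
(M\boxtimes M')[X,Y]=M[X]\otimes_\cD M'[Y].
\]
Taking values preserves colimits, detects equivalences and defines a t-structure.

The coface maps of $\pi_*E^{\otimes\bullet+1}$ are faithfully flat. Comparing values shows that $\cE^s=\cE^0\otimes_{\cD^0}\cD^s$, and that the coface functors are t-exact, conservative and compatible with $N$. We regard $\cD^\bullet$ and $\cE^\bullet$ as semicosimplicial diagrams and denote their limits by $\hD$ and $\hE$. Connectivity in these limits can be checked at $s=0$. The t-exact functor $L\colon\cE(\cC)\to\hE$ has right adjoint $R=\Tot$, and $LR\simeq\mathrm{id}$ on bounded objects by flat descent. We continue to write $\nu X$ for $L\nu X$.

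\begin{lem}\label{lem:amp}
For compact $X$ and $Y$, the cofiber of $N(X)\otimes N(Y)\to N(X\otimes Y)$ lies in degrees $[0,n)$. Consequently, for the counit $\epsilon_X\colon N(X)\to\nu X$ in $\hE$ there is a map $\delta_X\colon\nu X\to N(X)(n)$ with $\epsilon_X\delta_X=\tau^n$ and $\delta_X\epsilon_X=\tau^n$.
\end{lem}
\begin{proof}
Work at $s=0$. Modulo $\tau$, the source is $E_*X\otimes_{E_*}E_*Y$, which lies in degrees $[0,n]$, and the target is discrete. On both, therefore, $\tau$ is injective on $\pi_{n-1}$ and bijective on $\pi_j$ for $j\ge n$. The given map is an equivalence after inverting $\tau$. So it too is injective on $\pi_{n-1}$ and bijective on $\pi_j$ for $j\ge n$, which is the first claim.

The cofibers just considered are the values of the cofiber of $\epsilon_X$. Hence $\tau^n$ is null on that cofiber, and we obtain $\delta_X$ with $\epsilon_X\delta_X=\tau^n$. The other identity can be checked after composing with $\epsilon_X$, because $N(\epsilon_X)$ is an equivalence.
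\end{proof}

\subsection{Formality in a range}

\begin{lem}\label{lem:formal}
There is a t-exact equivalence $\cD^\bullet_\alg/\tau^q\simeq\cD^\bullet_\tp/\tau^q$ of diagrams of algebras over filtered spectra.
\end{lem}
\begin{proof}
We must identify the truncations $t_{<q}$, formed in filtered spectra, of the Whitehead towers of $E^{\otimes\bullet+1}$ and $H\pi_*E^{\otimes\bullet+1}$.

Let $E'=E^{h\F_p^\times}$, so that $\pi_*E'=A[u^{\pm(p-1)}]$. The ring $\pi_*E'^{\otimes s}$ embeds in the torsion-free ring $\pi_*E^{\otimes s}$. It is concentrated in degrees divisible by $q$, because this holds rationally. For any $\mathbb E_\infty$-ring $S$ with this property, $t_{\ge*}S$ is left Kan extended from the indexing set $q\Z$. Its truncation $t_{<q}$ is the left Kan extension of the algebra $(\Sigma^{qj}\pi_{qj}S)_j$. The latter lies in the heart of the diagonal t-structure on $q\Z$-filtered spectra, so it is a functor of the graded ring $\pi_*S$ alone. This gives the identification for $E'$.

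Finally, $\pi_*E^{\otimes s}$ is finite \'etale over $\pi_*E'^{\otimes s}$. The two truncated algebras for $E$ are thus flat over the common one for $E'$, with the same \'etale $\pi_0$. Their relative cotangent complexes vanish, so induction on the Postnikov tower identifies them functorially.
\end{proof}

\section{The cotangent complex}

This section bounds the $\tau$-torsion in the groups that obstruct lifting symmetric monoidal functors out of $\cE_\alg$.

\subsection{The inertia algebra}
Let $\mu\colon\cE^s\otimes_{\cD^s}\cE^s\to\cE^s$ be the multiplication, and let $\Delta$ be the image of the unit under its right adjoint. Then $\Delta[X,Y]=N(X\otimes Y)$. The right adjoint is conservative, preserves colimits and satisfies the projection formula, so $\cE^s$ is the category of $\Delta$-modules. The augmented commutative algebras $\mu\Delta$ assemble to an object
\[
\cL=\one\oplus I\in\CAlg(\hE),\qquad I\simeq\mu(\Delta/\one).
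\]
Let $Q$ be its topological Andr\'e--Quillen homology. Thus $\Map(Q,J)$ is the space of augmented algebra maps $\cL\to\one\oplus J$.

\begin{lem}\label{lem:inertia}
The object $I$ is connective and $\tau^n\colon I\to I(n)$ is null. For a map of $\cD^s$-algebras $\Phi\colon\cE^s\to\cN$, the space of automorphisms of $\Phi$ is $\Map_{\CAlg(\cN)}(\Phi\cL,\one)$. In particular, $\cL$ is a cogroup in $\CAlg(\hE)$.
\end{lem}
\begin{proof}
By Lemma \ref{lem:amp}, $\Delta/\one$ lies in degrees $[0,n)$. This gives the first sentence. The loop space of $\Map_{\cD^s}(\cE^s,\cN)$ at $\Phi$ is the fiber of the diagonal map. That fiber is the space of factorizations of $\Phi\mu$ through $\mu$. By the universal property of $\Delta$-modules \cite[Section 4.8.5]{HA}, it is the space of algebra maps $\Phi\mu\Delta\to\one$. Taking $\cN=\Mod_B(\cE^s)$ and passing to the limit over $s$ shows that $\cL$ corepresents a group-valued functor of $B$.
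\end{proof}

Recall the augmentation ideal filtration $I=I^1\leftarrow I^2\leftarrow\cdots$ of \cite{KP}. It is natural, commutes with sifted colimits and with maps of algebras between categories, and has $I^w/I^{w+1}\simeq\Sym^wQ$. For the free non-unital algebra on $M$, it is given by $I^w=\bigoplus_{i\ge w}\Sym^iM$. The bar resolution therefore shows that each $I^w$ is connective. It also shows the following, for any subcategory $\cG$ closed under colimits and tensor products:
\begin{equation}\label{eq:powers}
I\in\Sigma\cG\quad\Longrightarrow\quad I^w\in\Sigma^w\cG .
\end{equation}

\begin{lem}\label{lem:split}
For $1\le w<p$, the sequence $I^{w+1}/I^p\to I^w/I^p\to\Sym^wQ$ splits.
\end{lem}
\begin{proof}
Choose a primitive root $l$ modulo $p$. Let $\psi$ be the endomorphism of the cogroup $\cL$ that corepresents the $l$-th power map. The comultiplication induces a counital map $Q\to Q\oplus Q$, which must be the diagonal. So $\psi$ acts on $Q$ by $l$.

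For $w<p$, the projection $Q^{\otimes w}\to\Sym^wQ$ is split, so $\psi$ acts on $\Sym^wQ$ by $l^w$. The integers $l,\dots,l^{p-1}$ are distinct modulo $p$. Hence $\psi-l^w$ is invertible on $I^{w+1}/I^p$. It also annihilates the boundary map $\Sym^wQ\to\Sigma I^{w+1}/I^p$, which is therefore null.
\end{proof}

\subsection{Valuation rings}
Let $\cV$ be the set of valuation rings between $A$ and its fraction field. Each $V\in\cV$ defines commutative $E$-algebras in $D(\cX)$ and $\Fr$, again denoted $V$. Their modules are the dg modules over $V$ and $V[u^{\pm1}]$ respectively. In either case, put $\cE_V=\cE(\Mod_V)$ and let $\phi\colon\cE^0\to\cE_V$ be the base change functor. Its right adjoint $\phi_*$ is t-exact, satisfies the projection formula, and sends $\nu W$ to $\nu W$. For $Z\in\hE$, we write $\phi Z$ for the image of its component in $\cE^0$.

\begin{prop}\label{prop:local}
For $\cC=\Fr$ and every $V\in\cV$, the object $\phi I^p$ is $(p-n-2)$-connective.
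\end{prop}

We first treat $\cC=D(\cX)$, for which $\cD^0$ consists of filtered complexes of $A$-modules. Every perfect complex over $V$ is a finite sum of shifts of \emph{cyclic} modules $W=V/aV$, where $a=0$ is allowed. It thus suffices to take values at cyclic modules.

Say that an object of $\cE_V$ or $\cE_V\otimes_{\cD^0}\cE_V$ has \emph{weight $\le w$} if the terms $F^v$ of all these values vanish for $v>w$. Say that it has \emph{total degree $\ge e$} if all the terms $F^v$ of all these values are $e$-connective. Twisting preserves total degree.

\begin{lem}\label{lem:kernel}
The object $K=(\phi\otimes\phi)(\Delta/\one)$ has weight $\le n$ and total degree $\ge1$.
\end{lem}
\begin{proof}
By the projection formulas, the value of $(\phi\otimes\phi)\Delta$ at $(W_1,W_2)$ is $N(\nu W_1\otimes_{\nu E}\nu W_2)$. The bar construction computes its terms as
\begin{equation}\label{eq:bar}
F^w=\big|\,t_{\ge w}(W_1\otimes_A\Lambda^{\otimes_A\bullet+1}\otimes_AW_2)\,\big|.
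\end{equation}
Since $\Lambda$ is flat on both sides, the complexes being truncated lie in degrees $[0,n]$. So $F^w$ is $w$-connective, vanishes for $w>n$, and equals $W_1\otimes_AW_2$ for $w\le0$. The value of the unit has $F^w=W_1\otimes_AW_2$ for $w\le0$ and $F^w=0$ for $w>0$. Take the cofiber.
\end{proof}

\begin{lem}\label{lem:weights}
The object $\phi I$ has weight $\le n$, and $\phi I^w$ has total degree $\ge w-1$.
\end{lem}
\begin{proof}
Note that $\phi I=\mu K$. The functor $F^v(-)[W_1,W_2]$ is corepresented by $(\nu W_1^\vee\boxtimes\nu W_2^\vee)(v)$. This object and its image under $\mu$ have weight $\le v$, because $W^\vee\otimes-=\Hom_V(W,-)$ preserves coconnective complexes. Consider the approximation to $K$ from the localizing subcategory generated by these objects with $v\le n$. It is an equivalence on $F^v$ for $v\le n$, and both sides vanish for $v>n$. So $K$ belongs to this subcategory, and $\mu K$ has weight $\le n$.

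For the second claim, put $G_V=\one$. For $W=V/aV$ with $a\neq0$, the cofiber sequence $\Sigma^{-1}V\xrightarrow{a}\Sigma^{-1}V\to W^\vee$ gives a map whose cofiber we call $G_W$:
\[
\nu(\Sigma^{-1}V)/a\longrightarrow\nu W^\vee\longrightarrow G_W .
\]
The value $G_W[W']$ has $F^0=\pi_0\Hom_V(W,W')$, and its other terms vanish. So all the objects $G_{W_1}\boxtimes G_{W_2}$ have total degree $\ge0$.

Conversely, we claim that any $M$ of total degree $\ge0$ is generated under colimits and extensions by their twists. Let $M'$ be the negative part of $M$ for the t-structure that these twists generate \cite[Proposition 1.4.4.11]{HA}. It still has total degree $\ge0$. Each term of $M'[V,V]$ is then both connective and $(-1)$-truncated, hence zero. It follows that
\[
\Hom((G_W\boxtimes\one)(v),M')=F^vM'[W,V],
\]
so these terms vanish for the same reason. The same argument treats $M'[V,W]$ and then $M'[W_1,W_2]$. Thus $M'=0$.

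Let $\cG\subset\cE_V$ be generated under colimits and extensions by the twists of finite tensor products of objects $G_W$. The claim and Lemma \ref{lem:kernel} give $\phi I\in\Sigma\cG$. By \eqref{eq:powers}, it remains to show that every product $G=G_{W_1}\otimes\dots\otimes G_{W_r}$ has total degree $\ge-1$.

We induct on $r$. We may assume that $W_i=V/a_iV$ with $a_i\ne0$, and that $a_1$ divides every $a_i$. Write $G=G_{W_1}\otimes G'$. There is a cofiber sequence
\[
\nu W_1^\vee\otimes G'\longrightarrow G\longrightarrow(G'/a_1)(-1),
\]
whose third term has total degree $\ge-1$ by induction. Since $a_i$ is null on $W_1^\vee$, the map $\Sigma^{-1}W_1^\vee\to W_1^\vee\otimes W_i^\vee$ is split injective with cofiber $W_1^\vee$. Hence $\nu W_1^\vee\otimes G_{W_i}$ is the cofiber of a map $\nu W_1^\vee(-1)\to\nu W_1^\vee$. So the first term is obtained by iterated cofibers from twists of $\nu W_1^\vee$, which has total degree $\ge-1$.
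\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:local}]
We continue with $\cC=D(\cX)$ and omit $\phi$. The object $\pi_jM$ is detected by the groups $\pi_{j+v}F^vM[W]$. So Lemma \ref{lem:weights} gives:
\begin{equation}\label{eq:null}
\pi_jI^w\to\pi_jI\ \text{ is zero for } j<w-n-1 .
\end{equation}
Suppose that $I^p$ is $m$-connective, where $0\le m\le p-n-3$. We show that it is $(m+1)$-connective.

Let $1\le w<p$ and $j\le m$. The map $\pi_jI^w\to\pi_j(I^w/I^p)$ is onto. The map $\pi_j(I^w/I^p)\to\pi_j(I/I^p)$ is injective by Lemma \ref{lem:split}. By \eqref{eq:null}, $\pi_j(I^w/I^p)$ therefore vanishes if $j<w-n-1$. Using Lemma \ref{lem:split} again, $\Sym^wQ$ is $\min(m+1,w-n-1)$-connective for $0\le w<p$.

Now let $w\ge p$. The cone of the identity of $Q$ is zero. Filtering its $w$-th symmetric power exhibits $\Sym^wQ$ as an iterated extension of the objects
\[
\Sigma^{-1}\big(\Sym^{w-i}Q\otimes\Sym^i(\Sigma Q)\big),\qquad 1\le i\le w .
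\]
If $w-i<p$, this object has connectivity at least $\min(m+1,w-n-2)=m+1$. By induction on $w$, every $\Sym^wQ$ with $w\ge p$ is thus $(m+1)$-connective. Hence $\pi_mI^w\to\pi_mI^p$ is onto for all $w\ge p$. Each group $\pi_{m+v}F^vI^w[W]$ vanishes for large $w$ by Lemma \ref{lem:weights}, so $\pi_mI^p=0$. This proves the proposition for $D(\cX)$.

Periodization $D(\cX)\to\Fr$ induces right t-exact algebra maps on all the categories above, and these commute with taking values. Every perfect $V[u^{\pm1}]$-module is a finite sum of shifts of periodized cyclic modules. Formula \eqref{eq:bar} holds for $\Fr$ with $u^{\pm1}$ adjoined inside the truncation. So the canonical algebra map from the periodization of $(\phi\otimes\phi)\Delta$ to its counterpart for $\Fr$ is an equivalence. The same then holds for $\phi\cL$ and for $\phi I^p$.
\end{proof}

\subsection{Descent from valuation rings}
In the rest of this section, $\cC=\Fr$. Consider the cofiltered system of blow-ups $f\colon\cY\to\cX$ along nonzero invariant ideals of $A$. The functors $f_*$ are derived, and have cohomological amplitude less than $n$.

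\begin{lem}\label{lem:blowup}\leavevmode
\begin{enumerate}
\item The map $\cO_\cX\to\colim_\cY f_*\cO_\cY$ has a retraction in $D(\cX)$.
\item Let $h$ be a map between compact objects of $\Fr$ such that $h\otimes V$ is null for all $V\in\cV$. Then $f^*h$ is locally null for all sufficiently large $\cY$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Let $C_\cY$ be the cofiber of $\cO_\cX\to f_*\cO_\cY$. Over $A$, its cohomology $H^j$ vanishes for $j\le0$, and is finitely generated with support in codimension greater than $j$. Since $A$ is regular, $\Ext^i_A(C_\cY,A)=0$ for $i\le0$. The descent spectral sequence then shows that $\Ext^i_\cX(C_\cY,\cO)=0$ for $i\le0$, and that $\Ext^1_\cX(C_\cY,\cO)$ injects into $\Ext^1_A(C_\cY,A)$.

For every proper surjection $Y\to\operatorname{Spec}A$ with $A$ regular and noetherian, the map $A\to R\Gamma(Y,\cO_Y)$ splits in $D(A)$ \cite[Theorem 1.2]{Bha}. So the space of retractions of $\cO_\cX\to f_*\cO_\cY$ is nonempty, and in fact contractible. Pass to the limit over $\cY$.

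(2) By duality, we may assume that $h$ is a map $\one\to X$. Over $A$, represent $X$ by a $2$-periodic complex of finite free modules. Represent $h$ by a cycle, and let $\partial$ be the matrix of the differential entering its degree. Then $h$ lies in the image of $\partial$ over every $V$. In particular, $\partial$ and $(\partial\,|\,h)$ have the same rank $\rho$.

Let $J$ be the ideal of $\rho$-minors of $(\partial\,|\,h)$. It is the first nonzero Fitting ideal of the cokernel of a differential in the cone of $h$. The homotopy type of the cone determines this cokernel up to projective summands. As the cone is defined over $\cX$ and $\Lambda$ is flat, $J$ is invariant.

Let $\cO_y$ be a local ring of the blow-up of $\operatorname{Spec}A$ along $J$, and choose $V\in\cV$ dominating it. Some $\rho$-minor of $\partial$ generates $JV$. It then generates the principal ideal $J\cO_y$. By Cramer's rule, $h$ lies in the image of $\partial$ over $\cO_y$.
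\end{proof}

\begin{prop}\label{prop:global}
Let $Z\in\hE$ be connective, and suppose that $\phi Z$ is $m$-connective for every $V\in\cV$. If $M=\Sigma^j\one_a(w)$ lies in degrees less than $m$, then $\tau^n\colon[Z,M]\to[Z,M(n)]$ is zero.
\end{prop}
\begin{proof}
We may replace $Z$ by $t_{<m}Z$, and write it as $LZ'$ with $Z'\in\cE(\cC)$ lying in degrees $[0,m)$. Then $Z'\otimes\nu V=\phi_*\phi Z$ is both $m$-connective and $(m-1)$-truncated, hence zero. Thus the homotopy objects of $Z'$ belong to the Serre subcategory $\cS\subset\cE(\cC)^\heartsuit$ of objects annihilated by every $\nu V$. It suffices to factor $\tau^n\colon R\one_a\to R\one_a(n)$ through a bounded-above presheaf $U$ with $\Hom(\cS,U)=0$.

Regarding $X^\vee$ as an object of $D(\cX)$, we have $R\one_a(X)=R\Gamma(\cX,t_{[0,a)}X^\vee)$. Define
\[
U(X)=R\Gamma\big(\cX,\colim_\cY f_*t_{[0,a)}f^*X^\vee\big).
\]
The amplitude of $f_*$ and Lemma \ref{lem:blowup}(1) give maps, natural in $X$ and $b$,
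\[
t_{\ge b}X^\vee\to\colim_\cY f_*t_{\ge b}f^*X^\vee\to t_{\ge b-n}\big(X^\vee\otimes\colim_\cY f_*\cO_\cY\big)\to t_{\ge b-n}X^\vee .
\]
Their composite is the canonical map. Taking the cofiber between $b=a$ and $b=0$ gives the factorization through $U$.

Call a map $g\colon X'\to X$ of compact objects a \emph{cover} if $g\otimes V$ is split surjective for all $V$. Let $X''$ be its fiber. The cokernel $D_g$ of $\pi_0\nu g$ lies in $\cS$, and it is the total cofiber of $\nu X''\to\nu X'\to\nu X$. By Lemma \ref{lem:blowup}(2), the boundary map $X\to\Sigma X''$ is locally null on all large $\cY$. So $t_{[0,a)}f^*(-)^\vee$ preserves this cofiber sequence, and $\Hom(D_g,U)=0$.

Finally, let $S\in\cS$ and $x\in S(X)$. Write $V$ as a filtered colimit of compact objects $X_\alpha$ under $\one$. Since $S\otimes\nu V=0$, the element $x$ vanishes on restriction along some $g_V\colon X\otimes X_\alpha^\vee\to X$. The map $g_V\otimes V$ is split surjective. A splitting over a valuation ring is defined over a finitely generated $A$-subalgebra. So the valuation rings over which $g_V$ splits form an open subset of the Riemann--Zariski space $\cV$, which is quasi-compact. A finite sum of the maps $g_V$ is therefore a cover that kills $x$.

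It follows that every object of $\cS$ has a resolution by sums of objects $D_g$. As $U$ is bounded above, $\Hom(\cS,U)=0$.
\end{proof}

\subsection{The torsion bound}

\begin{thm}\label{thm:torsion}
If $M=\Sigma^j\one_a(w)\in\hE_\alg$ lies in degrees at most $p-2$, then
\[
\tau^{2n}\colon[Q,M]\longrightarrow[Q,M(2n)]
\]
is zero.
\end{thm}
\begin{proof}
By Lemma \ref{lem:split}, we may replace $Q$ by $I/I^p$. For $x\colon I/I^p\to M$, the map $\tau^nx$ vanishes on $I$ by Lemma \ref{lem:inertia}. It therefore factors through a map $\Sigma I^p\to M(n)$. The target lies in degrees less than $p-n-1$. The source is $(p-n-1)$-connective over every valuation ring, by Proposition \ref{prop:local}. Apply Proposition \ref{prop:global}.
\end{proof}

\section{Comparison}

We now construct the equivalence. Assume throughout this section that $2p\ge(n+1)(5n+3)$. We identify $\cD^\bullet_\alg/\tau^q$ and $\cD^\bullet_\tp/\tau^q$ by Lemma \ref{lem:formal}, and drop the subscripts.

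\begin{defn}
A \emph{comparison of level} $m\le q$ is a map
\[
\Phi\colon\cE^\bullet_\alg/\tau^m\longrightarrow\cE^\bullet_\tp/\tau^m
\]
of diagrams of $\cD^\bullet/\tau^m$-algebras that is termwise right t-exact and fully faithful.
\end{defn}

By the projection formula, full faithfulness says that the right adjoint preserves the unit. This can be checked modulo $\tau$, since $\one_m$ is a finite extension of $\one_1$-modules. In particular, a comparison reduces to a comparison of any lower level.

\subsection{Matching objects}
Call compact objects $X\in\cC_\alg$ and $Y\in\cC_\tp$ \emph{matched} if $N(X)\otimes\one_q\simeq N(Y)\otimes\one_q$ in $\hD/\tau^q$. Matched objects have isomorphic homology comodules.

\begin{lem}\label{lem:realize}
Every compact object on either side is matched with one on the other.
\end{lem}
\begin{proof}
View $N(X)\otimes\one_q$ as a $\one_q$-module in $\hD_\tp$. Its reduction modulo $\tau$ is the comodule $H=E_*X$. The Goerss--Hopkins obstruction to lifting such a module from $\one_j$ to $\one_{j+1}$ lies in $\Ext^{j+2,j}(H,H)$; see \cite{PV,Pst21}. It vanishes for $j\ge q$ by (F2). The limit of the lifts is discrete modulo $\tau$, so it is the Whitehead tower of a descent datum. By (F1), it is $N(Y)$ for some $Y\in\cC_\tp$. As $E_*Y=H$ is finitely generated, $Y$ is dualizable and hence compact. The other direction is the same.
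\end{proof}

Call an object $M$ \emph{$m$-periodic} if it lies in degrees $[0,m)$ and $\tau\colon M\to M(1)$ is bijective on $\pi_j$ for $0\le j\le m-2$.

\begin{lem}\label{lem:match}
Let $\Phi_\alg\colon\hE_\alg/\tau^q\to\cN$ and $\Phi_\tp\colon\hE_\tp/\tau^q\to\cN$ be right t-exact maps of $\hD/\tau^q$-algebras. Suppose that the unit of $\cN$ is $m$-periodic, with $m>2n$. If $X$ and $Y$ are matched, then
\[
t_{<m-n}\Phi_\alg\nu X\simeq t_{<m-n}\Phi_\tp\nu Y .
\]
\end{lem}
\begin{proof}
The objects $M=\Phi_\alg\nu X$ and $M'=\Phi_\tp\nu Y$ are connective and have connective duals. Tensoring with them is thus t-exact, so both are $m$-periodic. The images of $N(X)$ and $N(Y)$ in $\cN$ agree. By Lemma \ref{lem:amp}, the maps $\epsilon_Y\delta_X\colon M\to M'(n)$ and $\epsilon_X\delta_Y\colon M'\to M(n)$ compose to $\tau^{2n}$ in both orders.

The map $\tau^n$ identifies $t_{<m-n}M'$ with $t_{\ge0}(M'(n))$, and likewise for $M$. So our maps induce maps between $t_{<m-n}M$ and $t_{<m-n}M'$. These are mutually inverse on $\pi_0$, where $\tau^{2n}$ is bijective. By periodicity they are equivalences.
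\end{proof}

\subsection{A first approximation}
The next lemma plays the role of arity approximation in \cite{Bar}.

\begin{lem}\label{lem:arity}
Let $B_0\to B_1\to\cdots$ be a filtered commutative algebra of connective objects. Suppose that the maps $B_1\to\dots\to B_r$ are equivalences, where $r\ge2$. Then there are a connective commutative $B_0$-algebra $\Theta$ and a map $B_1\to\Theta$ under $B_0$ with $(r-1)$-connective cofiber.
\end{lem}
\begin{proof}
Work in $B_0$-modules. We build filtered algebras $\one=C^{(0)}\to C^{(1)}\to\cdots$ over $B_\bullet$. Let $U_w$ be the fiber of $C^{(w-1)}_w\to B_w$, placed in filtration $w$, and put
\[
C^{(w)}=C^{(w-1)}\otimes_{\Sym U_w}\one .
\]
Then $C^{(w)}\to B_\bullet$ is an equivalence in filtrations at most $w$. This construction commutes with passage to the associated graded.

In gradings at most $r$, the associated graded of $B_\bullet$ is the trivial square-zero algebra $T=\one\oplus B_1/B_0$, with $B_1/B_0$ in grading one. So $\operatorname{gr}C^{(r)}=T^{(r)}$, where $T=\colim T^{(w)}$ is the same construction applied to $T$.

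The cells attached to $T^{(w-1)}$ form the grading $w$ part of the Andr\'e--Quillen homology of $T$. This is $(\partial_w\otimes(B_1/B_0)^{\otimes w})_{h\Sigma_w}$, where $\partial_w$ is a doubly suspended partition complex, a wedge of $(w-1)$-spheres; see \cite{Kuh}. It is thus $(w-1)$-connective. Hence $T^{(r)}\to T$ has $r$-connective cofiber, and $\operatorname{gr}_vC^{(r)}$ is $(r-1)$-connective for $v>r$. Take $\Theta=\colim_vC^{(r)}_v$.
\end{proof}

\begin{prop}\label{prop:base}
There is a comparison of level $4n+1$.
\end{prop}
\begin{proof}
Let $\cB^s$ be the tensor product of $\cE^s_\alg/\tau^q$ and $\cE^s_\tp/\tau^q$ over $\cD^s/\tau^q$, and let $\hB$ be the limit. At $s=0$, the value of the unit at $(X,Y)$ is a $\one_q$-module whose base change to $\one_1$ is $E_*X\otimes_{E_*}E_*Y$. The cofiber of $\tau\colon\one_q(-1)\to\one_q$ has homotopy only in degrees $0$ and $q+1$. So in $\hB$, the cofiber of $\tau\colon\one(-1)\to\one$ has no homotopy in degrees $n+1,\dots,q$. Therefore $\tau\colon\one\to\one(1)$ is bijective on $\pi_i$ for $n\le i\le q-2$.

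Put $m=5n+1$ and consider the filtered commutative algebra $B_j=t_{[0,m)}(\one(jn))$ in $\hB$. Our assumption on $p$ says exactly that $(m+2)n\le q-m$. Hence the maps $B_1\to\dots\to B_{m+2}$ are equivalences, and $B_1$ is $m$-periodic. Applying Lemma \ref{lem:arity} and truncating gives a commutative algebra $\Theta$ that is equivalent to $B_1$ under the unit.

Its values include $\Theta[X,\one]=t_{<m}N(X)$ and $\Theta[\one,Y]=t_{<m}N(Y)$. So with $\Theta'=t_{<4n+1}\Theta$, both functors
\[
\cE^s_\alg/\tau^{4n+1}\longrightarrow\Mod_{\Theta'}(\cB^s)\longleftarrow\cE^s_\tp/\tau^{4n+1}
\]
are fully faithful. Lemma \ref{lem:match}, applied to $\cN=\Mod_\Theta(\hB)$, shows that they identify $\nu X$ and $\nu Y$ whenever $X$ and $Y$ are matched. By Lemma \ref{lem:realize}, they have the same image. The resulting equivalence is a comparison.
\end{proof}

\subsection{Lifting}
For a connective commutative $\one_q$-algebra $B$ in $\hE_\tp$, let $\cM(B)$ be the space of right t-exact maps of $\cD^\bullet_\alg$-algebras
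\[
\cE^\bullet_\alg\longrightarrow\Mod_B(\cE^\bullet_\tp).
\]
A comparison of level $m$ is a point of $\cM(\one_m)$ whose reduction modulo $\tau$ is fully faithful.

Connective modules satisfy patching along pullbacks of $\pi_0$-surjections. This is \cite[Theorem 16.2.0.2]{SAG}, here for connective rings with several objects. So $\cM$ preserves the pullback squares that define square-zero extensions.

Fix $\Phi\in\cM(B)$. For a connective $B$-module $J$, let $T(J)$ be the fiber of $\cM(B\oplus J)\to\cM(B)$ over $\Phi$. Then $T(J)\simeq\Omega T(\Sigma J)$ by patching, and $\Omega T(J)\simeq\Map_B(\Phi Q,J)$ by Lemma \ref{lem:inertia}. A square-zero extension of $B$ by $J$ thus determines a class in
\[
\pi_0T(\Sigma J)\cong[\Phi Q,\Sigma^2J]_B .
\]
This class is natural in the extension, and it vanishes if and only if $\Phi$ lifts. Recall also that a map of connective commutative algebras with fiber in degrees $[e,2e)$ is a square-zero extension, functorially for fixed $e$ \cite[Theorem 7.4.1.26]{HA}.

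\begin{prop}\label{prop:newton}
Let $4n+1\le m\le p-2n-4$. If there is a comparison of level $m$, then there is one of level $m+1$.
\end{prop}
\begin{proof}
Put $c=2n$ and let $\Phi$ be a comparison of level $m$. Consider the three extensions
\[
\one_{m+c+1}\to\one_m,\qquad\one_{m+1}\to\one_m,\qquad\one_{m+1}\to\one_{m-c}.
\]
These are maps of $\one_q$-algebras, and each extension maps to the next. The fibers of the first two lie in degrees $[m,2m)$. Since $m\ge2c+1$, the fibers of the last two lie in degrees $[m-c,2(m-c))$. So these are maps of square-zero extensions.

The composite map on fibers is
\[
\tau^c\colon\one_{c+1}(-m)\longrightarrow\one_{c+1}(c-m).
\]
This identification respects $\one_m$-module structures, because only $2c+1\le m$ consecutive degrees are involved. The obstruction for the third extension is therefore $\tau^c$ times the obstruction for the first.

As $\Phi$ is fully faithful and $\cD^\bullet/\tau^m$-linear, we may compute this product on the algebraic side. There the first obstruction is an element of $[Q,\Sigma^2\one_{c+1}(-m)]$. The target has top degree $m+c+2\le p-2$, so the product is zero by Theorem \ref{thm:torsion}. Hence the reduction of $\Phi$ to level $m-c$ lifts to $\cM(\one_{m+1})$. The lift agrees with $\Phi$ modulo $\tau$, so it is a comparison.
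\end{proof}

\subsection{The proof of the main result}
Two lemmas return us from deformations to homotopy categories. In both, $\cC$ is $\cC_\alg$ or $\cC_\tp$.

\begin{lem}\label{lem:compact}
For $m>d$, the symmetric monoidal functor $\cC^\omega\to\hE/\tau^m$ sending $X$ to $\nu X\otimes\one_m$ is fully faithful on $h_{m-d}$.
\end{lem}
\begin{proof}
Let $H^\bullet=\Hom(X,Y\otimes E^{\otimes\bullet+1})$, so that $\Hom(X,Y)=\Tot H^\bullet$. The mapping spectrum in the target is $\Tot t_{[0,m)}H^\bullet$. The spectra $\Tot t_{\ge0}H^\bullet$ and $\Tot H^\bullet$ have the same connective cover. The spectrum $\Tot t_{\ge m}H^\bullet$ is $(m-d)$-connective by (F2), since $\pi_*H^\bullet$ is a cobar complex.
\end{proof}

\begin{lem}\label{lem:big}
As a symmetric monoidal category, $h_k\cC$ is determined by $h_{k+1}\cC^\omega$.
\end{lem}
\begin{proof}
The category $\cE(\cC)/\tau^{k+1}$ consists of the additive presheaves on $h_{k+1}\cC^\omega$. Let $\mathcal F$ be its full subcategory of connective objects whose base change to $\one_1$ is a discrete flat $h_1\cC^\omega$-module. There is a symmetric monoidal functor $\cC\to\mathcal F$ sending $X$ to $\nu X\otimes\one_{k+1}$. We show that it is an equivalence on $h_k$.

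By (F3), $h_1\cC^\omega$ is countable, so its flat modules have projective dimension at most one; see \cite{Nee}. Hence every $\nu X$, and every object of $\mathcal F$, is the cofiber of a map of free objects that is injective on $\pi_0$. It follows that $\Hom(\nu X,t_{\ge k+1}\nu Y)$ is $k$-connective, which gives full faithfulness on $h_k$. For an object of $\mathcal F$, lift the presenting map to a map between sums of compact objects of $\cC$. Injectivity on $\pi_0$ implies that $\nu$ preserves its cofiber. This gives essential surjectivity.
\end{proof}

\begin{thm}\label{thm:main}
If $2p\ge(n+1)(5n+3)$ and $1\le k\le p-(n+2)^2$, then there is a symmetric monoidal equivalence $h_k\Fr\simeq h_k\Sp$. It preserves compact objects and their homology comodules.
\end{thm}
\begin{proof}
Put $m=p-2n-3$. Since $p>(n+2)^2$, we have $m\ge4n+1$. Propositions \ref{prop:base} and \ref{prop:newton} provide a comparison $\Phi$ of level $m$.

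Apply Lemma \ref{lem:match} with $\cN=\hE_\tp/\tau^m$. It shows that the reduction of $\Phi$ to level $m-n$ sends $\nu X\otimes\one_{m-n}$ to $\nu Y\otimes\one_{m-n}$ whenever $X$ and $Y$ are matched. By Lemma \ref{lem:realize}, this reduction restricts to a symmetric monoidal equivalence between the full subcategories spanned by these objects. Lemma \ref{lem:compact} then gives
\[
h_{m-n-d}\,\cC_\alg^\omega\simeq h_{m-n-d}\,\cC_\tp^\omega .
\]
As $m-n-d-1=p-(n+2)^2$, Lemma \ref{lem:big} completes the proof.
\end{proof}

\section{Applications}

We transport the multiplications on algebraic Smith--Toda complexes to topology. The simplest of them then gives the upper bound in the main theorem.

\subsection{Local Smith--Toda complexes}

\begin{cor}\label{cor:ST}
Let $p$ and $k$ be as in Theorem \ref{thm:main}, and let $0\le j<n$. There is a compact $E(n)$-local spectrum with homology $E_*/(p,v_1,\dots,v_j)$ that is a commutative algebra in $h_k\Sp$. Its homotopy unital multiplication extends to a non-unital $\mathbb A_{k+2}$-structure.
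\end{cor}
\begin{proof}
The ideal $(p,v_1,\dots,v_j)$ is invariant, so the quotient defines a compact commutative algebra in $\Fr$. Take its image under the equivalence. The map from its endomorphism operad to the $(k-1)$-truncation has $(k-1)$-connected fibers. The non-unital operad $\mathbb A_{k+2}$ is built from free cells of dimension at most $k$, so its action lifts.
\end{proof}

\subsection{The upper bound}

\begin{thm}
Let $p$ be odd, $n\ge1$ and $k\ge p-2$. There is no symmetric monoidal equivalence between $h_k\Sp$ and $h_k\mathcal A$ for any $H\Z$-linear presentably symmetric monoidal stable $\infty$-category $\mathcal A$. In particular, there is none with $h_k\Fr$.
\end{thm}
\begin{proof}
Such an equivalence would carry $\one\otimes_\Z\F_p$ to a commutative algebra $B$ in $h_k\Sp$. Its unit is killed by $p$, and every map out of $\one$ that is killed by $p$ factors through its unit. So there are maps $S^0/p\to B\to L_nS^0/p$ under the sphere.

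Let $U$ be the $(p-2)$-skeleton of the standard model of $EC_p$. The map from $\Map(B^{\otimes p},B)$ to its $(k-1)$-truncation has $(p-3)$-connected fibers. The multiplication therefore lifts to a $C_p$-equivariant map $U\to\Map(B^{\otimes p},B)$. We obtain a map
\[
D=U_+\otimes_{C_p}(S^0/p)^{\otimes p}\longrightarrow L_1S^0/p
\]
that restricts to the unit on the bottom cell. The spectrum $t_{[0,q)}L_1S^0/p\simeq t_{<q}S^0/p$ has two nonzero homotopy groups, with $k$-invariant a unit multiple of $P^1$. Hence the generator $x\in H^0(D;\F_p)$ satisfies $P^1x=0$.

On the other hand, $x$ is the composite $D\to(H\F_p^{\otimes p})_{hC_p}\to H\F_p$. Identify the top class of $S^0/p$ with the Milnor generator $\tau_0$. Then $x$ sends $e_{p-2}\otimes\tau_0^{\otimes p}\in H_q(D;\F_p)$ to a unit multiple of the Dyer--Lashof operation $\beta Q^1\tau_0$. By Steinberger's calculation \cite[Theorem III.2.2]{BMMS}, this equals $\pm\xi_1$. Thus $P^1x\ne0$, a contradiction.
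\end{proof}

\end{document}
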